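# Atomic classes with few models are ω-stable and have homogeneous-universal models

Claude

*Autonomous unpublished manuscript*

We study the class **K** of atomic models of a complete countable first order theory, ordered by elementary submodel. Up to a change of vocabulary, these are the classes defined by complete sentences of $L_{\omega_1,\omega}$ [1, Chapter 6]. Such a class need not have amalgamation, and the usual ways of deducing amalgamation from a bound on the number of models rely on a guessing principle. Baldwin and Shelah [7] combine $\Box$ and $\Diamond$ to obtain a unique chain homogeneous-universal model in an abstract class with few models, and they ask whether ZFC suffices. For atomic classes the basic result is Shelah's [9], who proved the following dichotomy assuming $2^{\aleph_0}<2^{\aleph_1}$. We remove that assumption.

**Main Theorem (ZFC).** *Suppose **K** has an uncountable model. Either **K** has $2^{\aleph_1}$ nonisomorphic models of power $\aleph_1$, or **K** is ω-stable. In the second case the countable models have the amalgamation property, and there is a unique homogeneous-universal model of power $\aleph_1$.*

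The theorem does not extend to $L(Q)$, where Martin's Axiom gives an $\aleph_1$-categorical class without amalgamation or ω-stability [10, §6]. For atomic classes several steps toward it were known in ZFC. Few models imply density of pseudo-minimal types [4], countably many types over the pseudo-closure of a finite set [8], and the existence of a rank [6]. In [5], ω-stability is derived from $\aleph_1$-categoricity together with a model of power $(2^{\aleph_0})^+$.

Two new constructions replace the weak diamond. The first builds models along a morass and compares them by Fodor's lemma. It yields *twins*: distinct tuples with the same type over a model. The second shows that a sufficiently generic tuple cannot separate twins. If it could, then either a direct attempt to code stationary sets would succeed, or its failure would let us separate the twins at one new place at a time, along a ladder.

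Section 1 fixes the context. Section 2 produces twins, and Sections 3 and 4 contain the second construction. Section 5 proves the Main Theorem, Section 6 lists problems, and Section 7 proves the set theoretic lemmas.

Pseudo-closure and domination come from [4, 6]. So does the method of forcing a model by finite approximations and returning to ZFC by iterated ultrapowers; see also [3]. The last step of Section 5 is close in spirit to [8], and the comparison in Section 2 resembles the comparison of Lipschitz trees in [11].

## 1. The Context

'Model' means member of **K**, and $\mathbb M$ is the countable model. Unless stated otherwise, tuples are finite and come from $\mathbb M$. We write $AB$ for $A\cup B$, and $a\equiv_D b$ for $\mathrm{tp}(a/D)=\mathrm{tp}(b/D)$.

Tuples of the same type are conjugate in $\mathbb M$. Every countable atomic set embeds elementarily in $\mathbb M$, extending any given finite elementary map. An automorphism-invariant property of tuples is a disjunction of complete formulas, so it makes sense in every model.

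For countable $M$, $S_{at}(M)$ is the set of types over $M$ realized in models extending $M$. The class is *ω-stable* if $S_{at}(\mathbb M)$ is countable. A type in $S_{at}(\mathbb M)$ is *constrained* if it is fixed by $\mathrm{Aut}(\mathbb M/D)$ for some finite $D$.

Let $\mathbb M^{eq}$ have a sort for every invariant equivalence relation on a power of $\mathbb M$. Adding countably many of these sorts, with their quotient maps, gives another atomic structure. The atomic models of its theory are the corresponding expansions of our models, so their number is unchanged. Hence results stated for $\mathbb M$ apply to such expansions. Classes of relations invariant over a finite set are treated as imaginaries in the usual way.

**1.1 Definition.** For finite $A$, $\mathrm{pcl}(A)$ is the intersection of all $M\preceq\mathbb M$ containing $A$.

This is a closure operator, and the definition extends to imaginaries.

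**1.2 Lemma.** *If $c\notin\mathrm{pcl}(A)$ and $B$ is finite, there is $B'\equiv_A B$ with $c\notin\mathrm{pcl}(AB')$.*

*Proof.* Choose $B'$ in a model that contains $A$ and omits $c$. ∎

**1.3 Facts.** Suppose **K** has at least one and fewer than $2^{\aleph_1}$ models of power $\aleph_1$.

1. If $2^{\aleph_0}<2^{\aleph_1}$, then **K** is ω-stable [9], [1, Chapter 18].
2. There are only countably many constrained types [5, §2.2].
3. There are no tuple $d$ and nonempty family $\mathcal D$ of finite sets with this property: for all $D\in\mathcal D$ and finite $B$, there are $B'\equiv_D B$, a finite $D'\supseteq DB'$, and $e\in\mathrm{pcl}(D'd)\setminus\mathrm{pcl}(D')$ with $D'e\in\mathcal D$.

The third fact follows from [6, Theorem 5.4.2], which says that the rank defined there is ordinal valued. Such a family would give $\mathrm{rk}(d/D)=\infty$ for all $D\in\mathcal D$.

**1.4 Assumptions.** Through Section 5 we assume that **K** has at least one and fewer than $2^{\aleph_1}$ models of power $\aleph_1$. By Fact 1.3(1) we may also assume $2^{\aleph_0}=2^{\aleph_1}$.

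A model of power $\aleph_1$ has at most $\aleph_1$ expansions by finitely many constants. So for a contradiction it suffices to find $2^{\aleph_0}$ nonisomorphic such expansions.

**1.5 Definition.** Let $A,P$ be finite and $c\in A\setminus\mathrm{pcl}(P)$. We say $c$ *dominates* $A$ over $P$ if, for every finite $D\supseteq P$,
$$e\in\mathrm{pcl}(DA)\setminus\mathrm{pcl}(D)\ \Longrightarrow\ c\in\mathrm{pcl}(De).$$

In that case $c$ dominates $AP'$ over any finite $P'\supseteq P$ with $c\notin\mathrm{pcl}(P')$.

**1.6 Lemma.** *If $c\in A\setminus\mathrm{pcl}(P)$, then $c$ dominates $A$ over some finite $P'\supseteq P$.*

*Proof.* Otherwise, by Lemma 1.2, the tuple $A$ and the family $\{D\supseteq P:c\notin\mathrm{pcl}(D)\}$ violate Fact 1.3(3). ∎

Say that $\mathrm{tp}(b/\mathbb M)\in S_{at}(\mathbb M)$ is *based on* the finite set $P\subseteq\mathbb M$ if
$$\mathrm{pcl}(Db)\cap\mathbb M^{eq}=\mathrm{pcl}(D)\quad\text{for all finite }D\text{ with }P\subseteq D\subseteq\mathbb M^{eq}.$$

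**1.7 Lemma.** *Every type in $S_{at}(\mathbb M)$ is based on a finite set.*

*Proof.* Otherwise choose a counterexample for each finite $P$, and expand $\mathbb M$ by the countably many sorts involved. Then $b$ and the family of all finite subsets of this expansion violate Fact 1.3(3), applied in a countable model containing $\mathbb M b$. ∎

## 2. Few models give twins

Throughout, $x$ is a tuple with a distinguished entry $c$. The corresponding entries of $x'$ and $x_i$ are $c'$ and $c_i$.

**2.1 Theorem.** *If $c\notin\mathrm{pcl}(P)$, there are $M\preceq\mathbb M$ containing $P$ and realizations $x_0,x_1$ of $\mathrm{tp}(x/P)$ with $x_0\equiv_M x_1$ and $c_0\ne c_1$.*

Call $x'$ a *near twin* of $x$ over $D$ if $x'\equiv_D x$ and $c'\notin\mathrm{pcl}(Dx)$. Near twins exist whenever $c\notin\mathrm{pcl}(D)$.

**2.2 Proposition.** *If $c$ dominates $x$ over $P$, there is a finite $D\supseteq P$ with $c\notin\mathrm{pcl}(D)$ such that the near twins of $x$ over $D$ have only finitely many types over $Px$.*

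*Proof of Theorem 2.1 from Proposition 2.2.* By Lemma 1.6 assume that $c$ dominates $x$ over $P$. Choose finite sets $P=P_0\subseteq P_1\subseteq\cdots$, with $c\notin\mathrm{pcl}(P_n)$, whose union is a model $M$. Arrange that the near twins of $x$ over $P_{n+1}$ have finitely many types over $P_nx$.

Pick a near twin $x^n$ over each $P_n$. Along a subsequence, $\mathrm{tp}(xx^n/P_m)$ is eventually constant for each $m$. A realization $x_0x_1$ of the limit type forms an atomic set with $M$. Embed this set in $\mathbb M$ over $P$. ∎

For the rest of the section suppose Proposition 2.2 fails for $x$ and $P$. We may assume that $x$ includes an enumeration of $P$.

Let $\Theta$ be the set of realizations of $\mathrm{tp}(c/P)$. By domination, pcl satisfies exchange on $\Theta$ over every finite $D\supseteq P$, and 'independent' refers to these pregeometries. Iterating Lemma 1.2, if $\bar c$ is independent over $A$, then any finite $B$ can be moved over $A$ so that $\bar c$ is independent over $AB$.

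**2.3 Lemma.** *Let $c_0,\dots,c_{k-1},\bar d$ be independent over $D$. Suppose each $c_i$ dominates $A_i$ over a subset of $DA_0\cdots A_{i-1}$. Then, for $i\le k$, the sequence $c_i,\dots,c_{k-1},\bar d$ is independent over $DA_0\cdots A_{i-1}$.*

*Proof.* It suffices to treat $i=1$. Let $e$ be a term other than $c_0$, and let $D'$ consist of $D$ and the terms other than $c_0,e$. If $e\in\mathrm{pcl}(D'A_0)$, then domination gives $c_0\in\mathrm{pcl}(D'e)$, which is false. ∎

A *tower* of height $k$ is a chain of finite sets $P\subseteq K(0)\subseteq\dots\subseteq K(k)=K$, with elements $c_i\in\Theta$ such that $c_i$ dominates $K(i+1)$ over $K(i)$.

**2.4 Lemma.** *Given a tower $K$ and a finite set $E$, there is a tower $K'\supseteq E$ with the same $c_i$ and with $K(i)\subseteq K'(i)$ for all $i$.*

*Proof.* Put $D_k=KE$ and proceed downward. Suppose $D_{i+1}\supseteq K(i+1)$ and $c_{i+1},\dots,c_{k-1}$ are independent over $D_{i+1}$. Choose $D_i\supseteq K(i)$ over which $c_i$ dominates $D_{i+1}$. Move $D_i$ over $D_{i+1}$ so that $c_{i+1},\dots,c_{k-1}$ are independent over $D_iD_{i+1}$. Then $c_i,\dots,c_{k-1}$ are independent over $D_i$. By Lemma 2.3 the sets $K'(i)=D_0\cdots D_i$ form a tower. ∎

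**2.5 The morass.** Velleman [12] proved in ZFC that there is a neat simplified $(\omega,1)$-morass. It consists of the following data.

There are natural numbers $s_n<k_n$ with $k_0=1$ and $k_{n+1}=2k_n-s_n$. The map $h_n:k_n\to k_{n+1}$ is the identity below $s_n$ and sends $s_n+j$ to $k_n+j$. For $m\le n$, $F_{mn}$ is the set of maps $k_m\to k_n$ obtained by applying, at each step $l$, either the inclusion or $h_l$. Finally there are sets $F_m$ of increasing maps $k_m\to\omega_1$ such that:

1. $F_m=\{g\circ f:g\in F_n,\ f\in F_{mn}\}$ for $m\le n$.
2. Any two members of $\bigcup_m F_m$ factor in this way through a single $g$.
3. The ranges of these maps cover $\omega_1$.

By induction, if $f,g$ both belong to $F_{mn}$, or both to $F_m$, and $f(i)=g(i')$, then $i=i'$ and $f,g$ agree below $i$. So each $\delta<\omega_1$ has a well defined *position* $\pi_n(\delta)<k_n$, the $i$ such that $\delta=f(i)$ for some $f\in F_n$. The position $\pi_{n+1}(\delta)$ is $\pi_n(\delta)$ or $h_n(\pi_n(\delta))$, and it determines $\pi_n(\delta)$.

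**2.6 Construction.** We build towers $K_n$ of height $k_n$, starting with $K_0(0)=P$ and $K_0(1)=x$. Given $K_n$, take $\sigma_n\in\mathrm{Aut}(\mathbb M/K_n(s_n))$ from Lemma 2.7 below. Continue the chain $K_n$ by the sets $K_n\cup\sigma_nK_n(i)$ for $s_n<i\le k_n$, and put $c_{h_n(i)}=\sigma_nc_i$. This is a tower by Lemmas 2.3 and 2.7(a). Enlarge it by Lemma 2.4 to a tower $K_{n+1}$ containing witnesses for all consistent instances of the first $n$ formulas with parameters in $K_n\cup\sigma_nK_n$.

For $f\in F_{mn}$, replacing each $h_l$ by $\sigma_l$ gives an elementary map $\hat f:K_m\to K_n$. Since $\sigma_l$ fixes $K_l(s_l)$, induction shows that $\hat f\restriction K_m(i)$ depends only on $f\restriction i$. It also shows that $\hat fK_m(i)\subseteq K_n(j)$ whenever $f[i]\subseteq j$. For $i<k_n$ put $x_i=\hat f(x)$, where $f\in F_{0n}$ and $f(0)=i$.

**2.7 Lemma.** *Given $K_0,\dots,K_n$ and a finite set $\Sigma$ of types, there is $\sigma\in\mathrm{Aut}(\mathbb M/K_n(s_n))$ such that:*

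(a) *the $c_i$ for $i<k_n$, together with the $\sigma c_i$ for $s_n\le i<k_n$, are independent over $K_n(0)$;*

(b) *if $f,g\in F_{mn}$ and $\operatorname{ran}f\cap\operatorname{ran}g\subseteq s_n$, then $(\hat fK_m,\sigma\hat gK_m)\equiv(\hat fK_m,\hat gK_m)$;*

(c) *$\mathrm{tp}(x_i,\sigma x_i)\notin\Sigma$ for $s_n\le i<k_n$.*

*Proof.* Write $K=K_n$. For $m\le n$ and $i<k_n$, choose $f\in F_{mn}$ and $j$ with $f(j)=i$, and put
$$A_m(i)=\hat fK_m(j+1),\qquad I_m(i)=f[j+1].$$
These sets do not depend on $f$, and they increase with $m$. For $s_n\le y<k_n$ let
$$Z_y=K(y)\cup\bigcup\{A_m(i):i>y,\ y\notin I_m(i)\}.$$
For each $i>y$ only the largest eligible $m$ matters. For that $m$, the element $c_i$ dominates $A_m(i)$ over $\hat fK_m(j)$. This base lies in $K(y)$ or in a set contributed by a smaller $i$. So Lemma 2.3 applies to the sets making up $Z_y$.

We choose automorphisms $\tau_y$ for $y=k_n-1,\dots,s_n$, in decreasing order. Write $\rho_y=\tau_{y+1}\circ\dots\circ\tau_{k_n-1}$. We require that $\tau_y$ fix $Z_y\cup\rho_yZ_y$ pointwise, and that the $c_i,\tau_ic_i$ for $i\ge y$ be independent over $K(y)$.

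Suppose this is done above $y$. Then $\rho_y$ fixes $K(y+1)$, and $\rho_yx_i=\tau_ix_i$ for $i>y$. The element $c_y$ and the $c_i,\rho_yc_i$ for $i>y$ are independent over $K(y)$. Apply Lemma 2.3 to the sets making up $Z_y$, followed by their images under $\rho_y$. It gives
$$c_y\notin\mathrm{pcl}(Z_y\cup\rho_yZ_y).$$
Since Proposition 2.2 fails, $x_y$ has a near twin $x'$ over this set with $\mathrm{tp}(x_y,x')\notin\Sigma$. Let $\tau_y$ fix the set and send $x_y$ to $x'$. This maintains the requirements.

Let $\sigma=\tau_{s_n}\circ\rho_{s_n}$. Then $\sigma x_i=\tau_ix_i$ for $i\ge s_n$, which gives (a) and (c).

For (b), put $V=\hat fK_m$ and $W=\hat gK_m$. Each $y\ge s_n$ is missing from the range of $f$ or from the range of $g$. Accordingly $V\subseteq Z_y$ or $W\subseteq Z_y$, so $\tau_y$ fixes $V$ or $\rho_yW$. In either case $(V,\tau_y\rho_yW)\equiv(V,\rho_yW)$, and (b) follows. ∎

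Let $N$ be the direct limit of copies of the $K_m$, one for each $f\in F_m$, with limit maps $\hat f:K_m\to N$. It is an atomic set closed under witnesses, hence a model. It has power $\aleph_1$. For $\delta<\omega_1$ let $x^\delta=\hat f(x)$, where $f\in F_0$ and $f(0)=\delta$.

**2.8 Lemma.** *Suppose $f,g\in F_m$ agree below $i$ and $f(i)=\delta\ne\varepsilon=g(i)$. Let $n\ge m$ be largest with $\pi_n(\delta)=\pi_n(\varepsilon)$, and put $f_l=\pi_l\circ f$ and $g_l=\pi_l\circ g$. Then*
$$(\hat fK_m,\hat gK_m)\equiv(\hat f_{n+1}K_m,\hat g_{n+1}K_m).$$

*Proof.* By 2.5(2), the left side has the type of $(\hat f_lK_m,\hat g_lK_m)$ for large $l$. We show that this type is constant for $l>n$.

For such $l$ we have $f_l(i)\ne g_l(i)$, so the two ranges meet exactly in $f_l[i]$. If $f_{l+1}$ and $g_{l+1}$ arise from $f_l$ and $g_l$ by the same map, the type is unchanged. Otherwise one arises by inclusion and the other by $h_l$. Since they still agree below $i$, we have $f_l[i]\subseteq s_l$, and Lemma 2.7(b) applies. ∎

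*Proof of Proposition 2.2.* Carry out the construction along a binary tree, with a tower $K_n^\eta$ for each $\eta\in2^n$. At stage $n$ treat the $\eta\in2^{n+1}$ in lexicographic order. When building $K^\eta_{n+1}$, let $\Sigma$ contain every type of length $2|x|$ realized in some $K^\nu_{n+1}$ with $\nu<\eta$. We obtain models $N^\eta$ for $\eta\in2^\omega$.

Suppose $\nu<\eta$ and $G:N^\eta\to N^\nu$ is an elementary embedding. For each limit $\delta$ choose $m$, beyond the first difference of $\nu$ and $\eta$, and $f_\delta\in F_m$ such that
$$\delta=f_\delta(i)\quad\text{and}\quad G(x^\delta)=\hat f_\delta(b)$$
for some $i<k_m$ and some tuple $b$ from $K^\nu_m$. By Fodor's lemma, two distinct ordinals $\delta,\varepsilon$ have the same $m$, $i$, $b$ and $f_\delta\restriction i$. Take $n$ as in Lemma 2.8.

That lemma, applied in $N^\nu$, shows that the type of $(Gx^\delta,Gx^\varepsilon)$ is realized in $K^\nu_{n+1}$. Applied in $N^\eta$ with $m=0$, it shows that $(x^\delta,x^\varepsilon)$ has, up to order, the type of $(x_j,\sigma^\eta_nx_j)$ for some $j\ge s_n$. This contradicts the choice of $\Sigma$. So there are $2^{\aleph_0}$ nonisomorphic models, contrary to 1.4. ∎

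## 3. Promises

**3.1 Definition.** A *promise* with parameters $E$ is an $\mathrm{Aut}(\mathbb M/E)$-invariant relation $\mathcal Q(u,D)$, between tuples $u$ of a fixed length and finite sets $D\supseteq E$, such that:

1. If $\mathcal Q(u,D)$ and $E\subseteq D'\subseteq D$, then $\mathcal Q(u,D')$.
2. If $\mathcal Q(u,D)$ and $B$ is finite, then $\mathcal Q(u,DB')$ for some $B'\equiv_DB$.

We say $u$ *keeps* $\mathcal Q$ over $D$. It keeps $\mathcal Q$ over an infinite set if it does so over every finite subset containing $E$.

Let $W$ be an invariant relation satisfying (1). Its *core* consists of the pairs $(u,D)$ such that $D$ lies in some $M\preceq\mathbb M$ with $W(u,D')$ for all finite $D'$ between $E$ and $M$. The core is a promise.

**3.2 Definition.** $\mathfrak F$ is the least family of promises with these properties.

1. It contains the promise $\mathcal G$ that $c\notin\mathrm{pcl}(D)$.
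2. For pairs $u=(b,b')$ of each length, it contains the core $\mathcal T$ of the relation $b\equiv_Db'$.
3. Suppose $\mathcal Q\in\mathfrak F$ has its parameters in the finite set $R$, and $c\notin\mathrm{pcl}(R)$. Then $\mathfrak F$ contains the promise $\mathcal Q[R,c]$, with parameters $Rc$, defined as the core of: '$u$ keeps $\mathcal Q$ over every $Y$ such that $R\subseteq Y\subseteq D$ and $c\notin\mathrm{pcl}(Y)$'.

Thus $\mathcal Q[R,c]$ is $\mathcal Q$ with an exception allowed at $c$. The family $\mathfrak F$ is countable and invariant.

**3.3 The forcing.** Fix a finite set $P$ and a stationary, costationary set $S\subseteq\omega_1$ of limit ordinals. A *level* is a pair $(\alpha,q)$ with $\alpha<\omega_1$ and $q\ge0$ rational, where $q=0$ is allowed only for $\alpha\in S$. Levels are ordered lexicographically, and $(\beta,q)$ is *below $\alpha$* if $\beta<\alpha$. Each level has countably many variables. A condition $p$ consists of:

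1. finitely many variables with values in $\mathbb M$, including fixed variables of level $(0,1)$ that name $P$;
2. at each of finitely many levels $\ell$, a *node*. This is a tuple of variables of level $\ell$ together with a promise from $\mathfrak F$ whose parameters are named at lower levels. The tuple must keep the promise over the set $p_{<\ell}$ of values of lower level.

Conditions conjugate over $P$ are identified, and an extension adds variables and nodes. A condition that uses a level $(\delta,0)$ must have there a *special node*, of a kind specified in each application.

**3.4 Lemma.** *If $q$ uses only levels $\le\ell$ and extends the restriction of $p$ to those levels, then $p$ and $q$ are compatible.*

*Proof.* Go upward through the nodes of $p$ at levels $\ell'>\ell$. At each one, use 3.1(2) to move the values of $q$ over $p_{<\ell'}$ so that the node keeps its promise over them together with $p_{<\ell'}$. This does not disturb the earlier nodes. ∎

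By the Δ-system lemma the forcing is ccc. By Lemma 3.4 we can densely add witnesses at the highest level of their parameters, and add nodes with promise $\mathcal G$ at new levels. So the generic filter gives a model $N$ of power $\aleph_1$. The elements named below $\alpha$ form a countable elementary submodel $N_\alpha$ for each $\alpha>0$, and these form a filtration.

Write $p^\alpha$ for the set of values of $p$ below $\alpha$. A finite $Y\supseteq p^\alpha$ is *admissible for $(p,\alpha)$* if each node of $p$ at a level $\ell$ not below $\alpha$ keeps its promise over $Y\cup p_{<\ell}$. Two facts are immediate.

**(A)** Every admissible $Y$ is named below $\alpha$ by some extension of $p$. (Use a level above those already used below $\alpha$.)

**(B)** If $q$ extends $p$, then $q^\alpha$ is admissible for $(p,\alpha)$.

The next lemma is proved in Section 7. In it, $\varphi(t)$ and $\psi(t)$ are ground model formulas of $L_{\omega_1,\omega}$, with constants for $P$ and a predicate for a submodel.

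**3.5 Lemma.** *Suppose a ccc forcing adds a model $N\supseteq P$ of power $\aleph_1$, with a filtration, and forces:*

1. *for $\delta\in S$, some $t$ satisfies $\varphi$ in $(N,N_\delta)$ and $\psi$ in $(N,N_\beta)$ for all $0<\beta<\delta$;*
2. *for limit $\alpha\notin S$, no $t$ satisfies $\varphi$ in $(N,N_\alpha)$ and $\psi$ in $(N,N_\beta)$ for cofinally many $\beta<\alpha$.*

*Then there are $2^{\aleph_1}$ nonisomorphic models of power $\aleph_1$.*

Now fix $x$ with $c\notin\mathrm{pcl}(P)$. Let $\mathbb P(x/P)$ be the forcing in which a level $(\delta,0)$, if used, contains a designated realization $x_\delta$ of $\mathrm{tp}(x/P)$. The special node is $c_\delta$ with promise $\mathcal G$.

A *test* for $x$ is a triple $(\mathcal Q,D,u)$ such that $D\supseteq P$ is finite, $u$ keeps $\mathcal Q\in\mathfrak F$ over $D$, and $c\notin\mathrm{pcl}(Du)$. The test *holds over* a model $M\supseteq D$ if $u$ keeps $\mathcal Q$ over $M$ and $c\notin\mathrm{pcl}(Yu)$ for all finite $Y\subseteq M$.

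Let $\mathcal R$ be a set of tests invariant over $Px$, so that it makes sense for every realization of $\mathrm{tp}(x/P)$. It is *dense* if every finite $D_0\supseteq P$ with $c\notin\mathrm{pcl}(D_0)$ lies in the set $D$ of some member.

**3.6 Proposition.** *If $\mathcal R$ is dense, then for some $\delta\in S$ a condition in $\mathbb P(x/P)$ forces that a test from $\mathcal R$ for $x_\delta$, with $u\in N$, holds over $N_\delta$.*

*Proof.* Let $\varphi(x')$ say of $(N,M)$ that:

- (i) $x'\equiv_Px$ and $c'\notin M$;
- (ii) every finite subset of $M$ lies in the set $D$ of a test from $\mathcal R$ for $x'$ with $Du\subseteq M$;
- (iii) no test from $\mathcal R$ for $x'$, with $u\in N$, holds over $M$.

For $\delta\in S$, density and Lemma 3.4 show that $x_\delta$ satisfies (i) and (ii) over $N_\delta$. If the proposition fails, it is forced to satisfy (iii) as well. By Lemma 3.5, with $\psi$ trivial, it suffices to show that $\varphi$ has no solution over $N_\alpha$ for limit $\alpha\notin S$.

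Let $p$ name $x'$ and force (i) and (ii) over $N_\alpha$. By (i) and (A), we have $c'\notin\mathrm{pcl}(Y)$ for every $Y$ admissible for $(p,\alpha)$. By (ii) and (B), there is a test $(\mathcal Q,D,u)$ from $\mathcal R$ for $x'$ such that $p^\alpha\subseteq D$ and $Du$ is admissible.

Extend $p$ to $p'$ by naming $D$ below $\alpha$, as in (A), and making $u$ a node with promise $\mathcal Q$. Place this node at a level $(\alpha,q)$ lower than all levels of $p$ that are not below $\alpha$. There is room because $\alpha\notin S$, and $p'$ is a condition because $Du$ is admissible.

The condition $p'$ forces that $u$ keeps $\mathcal Q$ over $N_\alpha$. If $Y$ is admissible for $(p',\alpha)$, then $Yu$ is admissible for $(p,\alpha)$, so $c'\notin\mathrm{pcl}(Yu)$. Thus $p'$ forces that (iii) fails. ∎

We use this proposition twice in the next proof.

**3.7 Lemma.** *If $c\notin\mathrm{pcl}(P)$, there is a finite $P^*\supseteq P$ with $c\notin\mathrm{pcl}(P^*)$ and the following property. For every test $(\mathcal Q,D,u)$ with $D\supseteq P^*$, there is a finite $R\supseteq D$ such that $c\notin\mathrm{pcl}(R)$ and $u$ keeps $\mathcal Q[R,c]$ over $Rx$.*

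*Proof.* In this proof, $D,D',D''$ range over finite supersets of $P$ whose pseudo-closure omits $c$. Call $(\mathcal Q,D,u)$ *available* over $D''\supseteq D$ if $(\mathcal Q,D'',u')$ is a test for some $u'\equiv_{Dx}u$. Call it *rare* if every $D'\supseteq D$ has an extension $D''$ over which it is not available.

In $\mathbb P(x/P)$, no rare test for $x_\delta$ can hold over $N_\delta$. Indeed, by genericity $N_\delta$ contains a set $D''$ over which the test is not available, whereas $u$ itself would witness availability. By Proposition 3.6 the rare tests are not dense. Choose $P^*$ witnessing this.

Now let $(\mathcal Q,D,u)$ be a test with $D\supseteq P^*$. It is not rare, so for some $D'\supseteq D$ it is available over every $D''\supseteq D'$. Hence the tests $(\mathcal Q,D'',u')$ with $u'\equiv_{Dx}u$ are dense over $D'$. Proposition 3.6 gives $\delta\in S$ and $p\in\mathbb P(x/D')$ that names such a $u'$ and forces it to keep $\mathcal Q$ over $N_\delta$. We may take the value of $x_\delta$ to be $x$.

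Put $R=p^\delta$. Using Lemma 3.4 repeatedly, add witnesses at level $(\delta,0)$. This produces a model $M\supseteq Rx$ such that each node of $p$ at a higher level $\ell$ keeps its promise over $M\cup p_{<\ell}$.

If $R\subseteq Y\subseteq M$ is finite and $c\notin\mathrm{pcl}(Y)$, then $Y$ is admissible for $(p,\delta)$. By (A), $u'$ keeps $\mathcal Q$ over $Y$. So $M$ witnesses that $u'$ keeps $\mathcal Q[R,c]$ over $Rx$. Finally apply an automorphism over $Dx$ that takes $u'$ to $u$. ∎

## 4. Separating twins along a ladder gives many models

**4.1 Theorem.** *If $c\notin\mathrm{pcl}(P_0)$, there is a finite $P\supseteq P_0$ with $c\notin\mathrm{pcl}(P)$ and the following property. Suppose $b\equiv_Mb'$ for some model $M\supseteq P$, and $x'\equiv_Px$ with $c'\notin\mathrm{pcl}(Pbb')$. Then $b\equiv_{Px'}b'$.*

*Proof.* By Lemmas 1.6 and 3.7, choose $P\supseteq P_0$ over which $c$ dominates $x$ and which has the property of $P^*$ in Lemma 3.7. Suppose the conclusion fails. Then some pair $u=(b,b')$ keeps $\mathcal T$ over $P$, while $c\notin\mathrm{pcl}(Pu)$ and $b\not\equiv_{Px}b'$.

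An *exception* is a pair $(R,d)$ with $R\supseteq P$ finite and $d\notin\mathrm{pcl}(R)$. A finite set $Y$ *avoids* it if $d\notin\mathrm{pcl}(RY)$. Call $t=(e,e')$ *almost twins* over $M$ if there are finitely many exceptions in $M$ such that $e\equiv_Ye'$ for every finite $Y\subseteq M$ that avoids them all. We apply Lemma 3.5 with $\psi$ expressing this property and $\varphi$ its negation.

*The forcing.* A special node at $(\delta,0)$ is now a realization $u_\delta$ of $\mathrm{tp}(u/P)$, together with a finite list of exceptions $(R_1,c_1),\dots,(R_n,c_n)$ named below $\delta$. We require that $R_jc_j\subseteq R_{j+1}$, and that $c_j$ be a node with promise $\mathcal G$ at a level above those of $R_j$. The promise of $u_\delta$ is
$$\mathcal T[R_1,c_1]\cdots[R_n,c_n].$$
Unwinding Definition 3.2, the two halves of $u_\delta$ have the same type over any subset of $p^\delta$ that avoids the listed exceptions.

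An extension of $p$ may also lengthen these lists, provided each new $c_j$ lies above all levels of $p$ below $\delta$. Lemma 3.4, the ccc, and (A) are unaffected.

When a list is lengthened, $u_\delta$ still keeps its former promise over everything below the first new $c_j$, since that set avoids all the new exceptions. Consequently (B) holds for $\alpha\notin S$ whenever $p$ has a variable at some level $(\alpha,q)$.

**Case I: $\delta\in S$.** We first show that the list at $\delta$ can always be lengthened. Let $\mathcal Q$ be the promise of $u_\delta$ in $p$, and put $D=p^\delta$. By Lemma 1.2, choose $x'$ with
$$(u_\delta,x')\equiv_P(u,x)\quad\text{and}\quad c'\notin\mathrm{pcl}(Du_\delta).$$
Lemma 3.7 gives $R\supseteq D$ such that $c'\notin\mathrm{pcl}(R)$ and $u_\delta$ keeps $\mathcal Q[R,c']$ over $Rx'$. Name $R$, and then $x'$, at two new levels below $\delta$, above all those in use and as high as we wish. Make $c'$ a node with promise $\mathcal G$ and append $(R,c')$ to the list. Lemma 3.4 takes care of the higher nodes of $p$.

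So the generic list is infinite, and its levels are cofinal below $\delta$. Cofinally many of its terms $c_j$ come with a tuple $x_j\equiv_Px$ such that $Px_j$ separates the halves of $u_\delta$.

Let $0<\beta<\delta$. Only finitely many $c_j$ are named below $\beta$, and every finite subset of $N_\beta$ avoids the remaining exceptions. So $u_\delta$ is a pair of almost twins over $N_\beta$.

On the other hand, take finitely many exceptions $(R,d)$ in $N_\delta$, and choose $x_j$ above them. For each of them $c_j\notin\mathrm{pcl}(Rd)$, so domination gives $d\notin\mathrm{pcl}(Rx_j)$. Thus $Px_j$ avoids them all, and $u_\delta$ is not a pair of almost twins over $N_\delta$.

**Case II: $\alpha\notin S$ is a limit.** Let $p$ name $t$ and force that it is a pair of almost twins over cofinally many $N_\beta$ with $\beta<\alpha$. We may assume that $p$ has a variable at some level with first coordinate $\alpha$.

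Choose $\beta<\alpha$, above all levels of $p$ below $\alpha$, and an extension $q$ of $p$ forcing that specified exceptions, named below $\beta$, witness that $t$ is a pair of almost twins over $N_\beta$. By (A), these exceptions work for the subsets of every set admissible for $(q,\beta)$.

Consider the variables of $q$ that lie below $\alpha$ but not below $\beta$. Move them, preserving the order of levels, to levels with first coordinate $\alpha$ lower than any such level in use. A special node that is moved becomes an ordinary node with its present promise. Call the resulting condition $q'$.

No variable of $p$ has moved. Nor has any $c_j$ that $q$ added to a list of $p$. So $q'$ extends $p$.

The sets admissible for $(q',\alpha)$ are exactly those admissible for $(q,\beta)$. By (B), $q'$ forces that $t$ is a pair of almost twins over $N_\alpha$.

Both hypotheses of Lemma 3.5 hold, contrary to 1.4. ∎

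The conclusion of Theorem 4.1 persists when $P$ is enlarged, as long as $c\notin\mathrm{pcl}(P)$. To see this, append the new parameters to both $b$ and $b'$.

## 5. Classes with few models are ω-stable

Fix a finite $P\subseteq\mathbb M$. For tuples of the same length, write $a\approx a'$ if $ab\equiv_Pa'b$ whenever $\mathrm{tp}(b/\mathbb M)$ is based on $P$. This equivalence relation is invariant over $P$, so it makes sense in every model containing $P$.

**5.1 Lemma.** *Every $\approx$-class meets every elementary submodel containing $P$.*

*Proof.* Let $c$ be the class of $a$, and suppose $c\notin\mathrm{pcl}(P)$. Apply Theorem 4.1 to $x=(c,a)$, obtaining $D\supseteq P$. After adding representatives by Lemma 1.2, we may take $D\subseteq\mathbb M$.

For tuples $b,b'$, write $b\sim b'$ if $b\equiv_{Dx'}b'$ for every $x'\equiv_Dx$ with $c'\notin\mathrm{pcl}(Dbb')$. This relation is transitive. Indeed, if $b\sim b'\sim b''$ and $c'\notin\mathrm{pcl}(Dbb'')$, we can move $b'$ over $Dbb''$ so that $c'\notin\mathrm{pcl}(Dbb'b'')$.

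Every $\sim$-class belongs to $\mathrm{pcl}(D)$. Otherwise Theorem 2.1 gives inequivalent tuples with the same type over a model containing $D$, contrary to the choice of $D$.

By Theorem 2.1 choose $M\preceq\mathbb M$ containing $D$, and realizations $x_i=(c_i,a_i)$ of $\mathrm{tp}(x/D)$, with $x_0\equiv_Mx_1$ and $c_0\ne c_1$. Neither $c_i$ lies in $M^{eq}$.

Let $\mathrm{tp}(b/\mathbb M)$ be based on $P$. There is $b^*\in M$ with $b\sim b^*$. Since $c_i\notin\mathrm{pcl}(Db^*)$, we also have $c_i\notin\mathrm{pcl}(Db^*b)$. Therefore
$$x_0b\equiv_Dx_0b^*\equiv_Dx_1b^*\equiv_Dx_1b.$$
As $b$ was arbitrary, $a_0\approx a_1$. This contradicts $c_0\ne c_1$. ∎

**5.2 Theorem.** *Every type in $S_{at}(\mathbb M)$ is constrained.*

*Proof.* Suppose $q=\mathrm{tp}(b/\mathbb M)$ is not constrained. By Lemma 1.7 it is based on some finite $P$. The function $v(a)=\mathrm{tp}(ab/P)$ determines $q$ and is constant on $\approx$-classes. Call a set $A$ of tuples *small* if $A$ and $v\restriction A$ are invariant over some finite set. We identify a type over a finite set with its set of realizations.

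**Claim.** *For some finite $D\supseteq P$, the union of the small complete types over $D$ is not small.*

Suppose not. Since $q$ is not constrained, some complete type over $P$ is not small. Moreover, a complete type that is not small has a completion that is not small over any larger finite set. So we obtain a type $p\in S_{at}(\mathbb M)$ none of whose restrictions to finite supersets of $P$ is small.

Realize $p$ by $a$ in a countable model extending $\mathbb M$. By Lemma 5.1, $a\approx a_0$ for some $a_0\in\mathbb M$. Then $v$ is constant on $p\restriction Pa_0$, so this restriction is small. This proves the claim.

Fix such a $D$. List the small complete types over $D$ as $A_n$ for $n<\omega$, and let $A$ be their union. A closed subgroup of countable index in $\mathrm{Aut}(\mathbb M/D)$ is open, so $v\restriction A$ has uncountably many conjugates over $D$.

Choose $e_n$ so that, for $a\in A_n$, the value $v(a)$ depends only on $\mathrm{tp}(ae_n/D)$. By the same rule, each $e\equiv_De_n$ defines a function $v_{n,e}$ on $A_n$ that is constant on $\approx$-classes. For countable models $D\subseteq M\preceq M'$ we have two facts.

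1. *A function on $A(M')$ that is constant on $\approx$-classes is determined by its restriction to $A(M)$, and likewise for each $A_n$.* Given $a\in A_n(M')$, take $a_0\approx a$ in $M$ and realize $\mathrm{tp}(a/Da_0)$ in $M$.
2. *For each $e\equiv_D e_n$ in $M'$ there is $e'\in M$ with $v_{n,e'}=v_{n,e}$.* Otherwise the class of $e$, under the relation of defining the same function, is outside $\mathrm{pcl}(D)$. Theorem 2.1 then gives two parameters that define different functions and have the same type over a model containing $D$. This contradicts (1).

Let $D\subseteq M\preceq N$ with $M$ countable. Call a tuple $t\in N$ *regular over $M$* if, for each $n$, there is $e\in M$ such that $\mathrm{tp}(at/P)=v_{n,e}(a)$ for all $a\in A_n(M)$. For regular $t,t'$, let $\Delta_M(t,t')$ be the least $n$ such that $at\not\equiv_Pat'$ for some $a\in A_n(M)$, or $\omega$ if there is none. For each $n$, the relation $\Delta_M\ge n$ is an equivalence relation with countably many classes.

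Build a continuous chain of countable models $N_\alpha\supseteq D$, with union $N$, and tuples $b_\alpha\in N_{\alpha+1}$. Let $b_\alpha$ realize the image of $q$ under an isomorphism $\mathbb M\to N_\alpha$ over $D$. Since $v\restriction A$ has uncountably many conjugates, (1) lets us make the functions $a\mapsto\mathrm{tp}(ab_\alpha/P)$ on $A(N_0)$ pairwise distinct. Together with (2), this gives:

$(*)$ For each $\gamma$, the $b_\alpha$ with $\alpha\ge\gamma$ are regular over $N_\gamma$, and $\Delta_{N_\gamma}$ is finite on distinct ones.

Take the universe of $N$ to be $\omega_1$. Let $\mathfrak M$ be the transitive collapse of a countable elementary submodel of a large $V_\theta$ containing all these objects. For each $B\subseteq\omega$ that is Cohen generic over $\mathfrak M$, apply Lemma 7.2 to the sets of regular tuples over the $N_\gamma$, and then apply Lemma 7.1 to the resulting extension. We obtain a model $N^B\supseteq D$ of power $\aleph_1$ with a filtration such that, for each member $M$ of the filtration:

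- by $(*)$, there are uncountably many regular tuples over $M$ with pairwise finite $\Delta_M$;
- the regular tuples over $M$ fall into countably many pieces, and on each piece all finite values of $\Delta_M$ lie in $B$.

Suppose $B\cap B'\subseteq n$, and let $G:N^B\to N^{B'}$ be an isomorphism over $D$. It carries some member $M$ of the first filtration onto a member of the second, and it preserves regularity and $\Delta$. Among uncountably many regular tuples with pairwise finite $\Delta_M$, we can find two that lie in one piece, have images in one piece, and satisfy $\Delta_M\ge n$. Their value of $\Delta_M$ lies in $B\cap B'$, which is impossible.

By Lemma 7.3 there are $2^{\aleph_0}$ almost disjoint choices of $B$. This contradicts 1.4. ∎

*Proof of the Main Theorem.* Theorem 5.2 and Fact 1.3(2) give ω-stability. The remaining assertions are standard consequences of it [1, Chapter 19], which we recall.

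Each type over a countable model $M$ has a countable orbit, so it is constrained. It therefore has a canonical atomic extension to any larger model. These extensions cohere, and this gives amalgamation.

There are only countably many atomic types over $Ma$, so there is a prime model over $Ma$. Amalgamating over such prime models and closing off, we obtain a countable $M^*\succeq M$ that realizes every atomic type over $Ma$ for every $a\in M^*$. Every countable extension of $M$ embeds in $M^*$ over $M$. The union of a continuous $\omega_1$-chain of these extensions is homogeneous-universal, and a back and forth argument gives uniqueness. ∎

## 6. Conclusions and Problems

For atomic classes at $\aleph_1$, the question of Baldwin and Shelah has a positive answer, with the ordinary notion of homogeneous-universal model. In particular every $\aleph_1$-categorical atomic class is ω-stable, so Baldwin's absolute characterization of $\aleph_1$-categoricity for ω-stable classes [2] covers all atomic classes.

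The proof also locates the difference from $L(Q)$. Theorem 2.1 uses the fact that every countable atomic set lies in a model. In $L(Q)$, realizing a limit of near twins may enlarge a set that is required to stay fixed.

The models constructed in [7] and in Section 2 satisfy nonembeddability conclusions. Our other constructions give only nonisomorphism.

**Question 1.** If an atomic class with an uncountable model is not ω-stable, must it have $2^{\aleph_1}$ models of power $\aleph_1$, none elementarily embeddable in another?

Sections 2 and 5 each produce $2^{\aleph_0}$ models, and we rely on Shelah's theorem when $2^{\aleph_0}<2^{\aleph_1}$.

**Question 2.** Is there a construction of $2^{\aleph_1}$ models that avoids this division into cases?

## 7. Appendix: Set Theoretic Lemmas

Here $\mathfrak M$ is a countable transitive model of a sufficiently large finite fragment of ZFC. The first lemma is the standard iteration of generic ultrapowers; see [3].

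**7.1 Lemma.** *Let $U\subseteq\omega_1^{\mathfrak M}$ be stationary and costationary in $\mathfrak M$, and let $X\subseteq\omega_1$. There is an elementary embedding $j:\mathfrak M\to\mathfrak M^*$ such that:*

1. *sets countable in $\mathfrak M$ acquire no new elements;*
2. *the $\omega_1$ of $\mathfrak M^*$ is the union of a continuous, strictly increasing $\omega_1$-chain of countable initial segments $I_\alpha$, where $I_\alpha$ is the set of predecessors of an element $\delta_\alpha$;*
3. *$\delta_\alpha\in j(C)$ for every club $C$ of $\mathfrak M$, and $\delta_\alpha\in j(U)$ if and only if $\alpha\in X$.*

*Proof.* Build an elementary chain of countable, possibly ill-founded, models $\mathfrak M_\alpha$, taking direct limits at limit stages. At stage $\alpha$, choose an $\mathfrak M_\alpha$-generic ultrafilter for the stationary subsets of its $\omega_1$. Let it contain the image of $U$ if $\alpha\in X$, and the complement otherwise. Let $\mathfrak M_{\alpha+1}$ be the ultrapower by functions in $\mathfrak M_\alpha$.

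By genericity and Fodor's lemma, the ultrafilter is normal over $\mathfrak M_\alpha$. So countable sets do not grow, and the identity function represents the least new countable ordinal $\delta_\alpha$. Łoś's theorem gives (3). ∎

By (1), $\mathfrak M^*$ has standard natural numbers and correctly evaluates the formulas of $L_{\omega_1,\omega}$ from $\mathfrak M$. Suppose $N\in\mathfrak M$ is a filtered model with universe $\omega_1^{\mathfrak M}$. Then $j(N)$ is a model of power $\aleph_1$. The sets $I_\alpha$ form a filtration of it, and $I_\alpha$ is the member of the internal filtration indexed by $\delta_\alpha$.

*Proof of Lemma 3.5.* Collapse a countable elementary submodel of a large $V_\theta$ containing the data, and force over the collapse. This gives a model $\mathfrak M$ containing $N$ and a stationary, costationary set $U$ that satisfy (1) and (2) of Lemma 3.5, with $U$ in place of $S$. For $X\subseteq\omega_1$, let $N^X$ be the image of $N$ given by Lemma 7.1.

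For limit $\alpha$, the $\delta_\beta$ with $\beta<\alpha$ are cofinal in $\delta_\alpha$. So the filtration $\langle I_\alpha\rangle$ of $N^X$ satisfies (1) at limit points in $X$ and (2) at limit points outside $X$. An isomorphism $N^X\cong N^{X'}$ over $P$ matches the filtrations on a club. At every limit point of this club, $X$ and $X'$ agree. There are $2^{\aleph_1}$ subsets of $\omega_1$ that are pairwise distinct modulo the club filter, and each model has at most $\aleph_1$ expansions by constants for $P$. ∎

**7.2 Lemma.** *In $\mathfrak M$, suppose that for each $\gamma<\omega_1$ we have a set $Z_\gamma$ and a function $\Delta_\gamma:Z_\gamma^2\to\omega+1$. Suppose that, for each $n<\omega$, the relation $\Delta_\gamma\ge n$ is an equivalence relation with countably many classes. Let $B$ be Cohen generic over $\mathfrak M$. Then, in some ccc extension of $\mathfrak M$ containing $B$, each $Z_\gamma$ is a countable union of sets on which the finite values of $\Delta_\gamma$ lie in $B$.*

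*Proof.* A condition is a pair $(\sigma,h)$, where $\sigma\in2^{<\omega}$ and $h$ maps finitely many pairs $(\gamma,z)$, with $z\in Z_\gamma$, into $\omega$. If $h(\gamma,z)=h(\gamma,z')$ and $n=\Delta_\gamma(z,z')$ is finite, we require $n<|\sigma|$ and $\sigma(n)=1$. Any new pair can be added to $h$ with an unused value.

Among uncountably many conditions there are two with the same $\sigma$ whose functions are compatible and have this further property: for each $\gamma$ occurring in both, they use the same pairs consisting of a class modulo $\Delta_\gamma\ge|\sigma|$ and a value of $h$. In the union of the two functions, each value of $\Delta_\gamma$ that must be checked either is at least $|\sigma|$ or was already checked in the first condition. Extending $\sigma$ by sufficiently many ones gives a common extension. So the forcing is ccc.

The first coordinate of a condition can be extended arbitrarily. Hence the map to Cohen forcing is a projection, and $B$ lifts to a generic filter. ∎

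**7.3 Lemma.** *There are $2^{\aleph_0}$ Cohen generic subsets of $\omega$ over $\mathfrak M$ with pairwise finite intersections.*

*Proof.* Choose consecutive finite intervals $J_n$ and sets $B_n\subseteq J_n$ such that any $B$ with $B\cap J_n=B_n$ meets the first $n$ dense open sets of $\mathfrak M$. This is possible because there are only finitely many patterns below $J_n$. Then $\bigcup_{n\in X}B_n$ is generic for every infinite $X$. Let $X$ range over an almost disjoint family of size $2^{\aleph_0}$. ∎
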